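\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\title{On faithful representations of $B_{n}$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the braid groups have no faithful representations of polynomial dimension in positive characteristic. For every prime $p$ and every $n\ge 64p$, a faithful representation of $B_{n}$ over a field of characteristic $p$ has dimension at least $n^{\sqrt{n/p}/12}$. In characteristic zero, dimension $n(n-1)/2$ suffices by the theorem of Bigelow and Krammer. We also show that the Lawrence--Krammer--Bigelow representation and all higher Lawrence representations are unfaithful modulo every prime once $n$ is large enough, and we give explicit braids in the kernels.
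\end{abstract}

\section{Introduction}

The \emph{Burau representation} $\beta_{n}$ of the braid group $B_{n}$ sends the standard generator $\sigma_{i}$, for $1\le i\le n-1$, to
\[
I_{i-1}\oplus\begin{pmatrix}1-t&t\\1&0\end{pmatrix}\oplus I_{n-i-1}\in\GL\left(n,\,\mathbb{Z}\left[t,t^{-1}\right]\right).
\]
It has a nontrivial kernel for $n\ge5$ by the work of Moody \cite{Moody}, Long--Paton \cite{LP} and Bigelow \cite{Big99}. Faithfulness for $n=4$ was recently announced by Bharathram--Birman--Brendle \cite{BBB}. The Burau representation is the first member of a family of homological representations $\mathcal{L}_{n,m}$, $m\ge1$, over $\Lambda:=\mathbb{Z}\left[q^{\pm1},t^{\pm1}\right]$, introduced by Lawrence \cite{Law}. The second member is the \emph{Lawrence--Krammer--Bigelow representation}, of rank $n(n-1)/2$. Bigelow \cite{Big01} and Krammer \cite{Kra} proved that it is faithful for every $n$, and Zheng \cite{Zheng} extended this to all $m\ge2$.

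Far less is known in characteristic $p$. Lee \cite{Lee3} showed that the faithfulness of $\beta_{3}$ modulo $p$ is decidable and verified it for $p\le13$; a proof for all $p$ is given by Bharathram--Birman \cite[Theorem 3.1]{BB}. The representation $\beta_{4}$ is unfaithful modulo $2$ and $3$ by Cooper--Long \cite{CL1,CL2} and modulo $5$ by Gibson--Williamson--Yacobi \cite{GWY}, although its restriction to the centralizer of a generator is faithful modulo every prime \cite{Lee4}. Behind these results lies the question of which representations of braid groups can be faithful in characteristic $p$ at all. The obvious candidate is the Lawrence--Krammer--Bigelow representation modulo $p$. However, Bigelow and Krammer both exclude cancellation by a positivity argument, which has no meaning over $\mathbb{F}_{p}$.

In this paper, we prove that this candidate fails, and that so does every other family of representations whose dimension is bounded by a polynomial in $n$.

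\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $m\ge1$, and let $L$ be the smallest power of $p$ greater than $2m$. If $n\ge4L(2m+1)+2$, then there is a nontrivial braid in $B_{n}$ which lies in the kernel of every homomorphism $B_{n}\to\GL(d,K)$ such that $K$ is a field of characteristic $p$ and
\[
d<\binom{\lfloor n/5\rfloor}{m+1}.
\]
In particular, when $n\ge64p$, every faithful representation of $B_{n}$ over a field of characteristic $p$ has dimension at least $n^{\sqrt{n/p}/12}$.
\end{theorem}

The field $K$ may have any transcendence degree, and the representation need not be irreducible. For the Lawrence representations, fewer strands are enough.

\begin{theorem}\label{thm:LKB}
The Lawrence--Krammer--Bigelow representation of $B_{n}$ modulo a prime $p$ is not faithful when
\[
n\ge\begin{cases}82,&p=2,\\92,&p=3,\\10p+2,&p\ge5.\end{cases}
\]
More generally, with $m$ and $L$ as in Theorem \ref{thm:main}, the representation $\mathcal{L}_{n,m}$ is not faithful modulo $p$ when $n\ge2L(2m+1)+2$. It is not faithful modulo an arbitrary integer $N\ge2$ when $n\ge2N\,(2m+1)!+2$.
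\end{theorem}

The least dimension of a faithful representation in a given characteristic was studied for various groups by Button \cite{But16}, who also proved that mapping class groups of genus at least $3$ are not linear in positive characteristic \cite{But19}. For braid groups, the lower bounds that we know of in the literature are linear in $n$; see Formanek \cite{For} and Brevidelli \cite{Bre25}. For complex representations of mapping class groups, Korkmaz \cite{Kor} and Brevidelli \cite{Bre25,Bre26} obtained bounds that are linear or quadratic in the genus. We do not decide whether $B_{n}$, $n\ge4$, has a faithful representation of some finite dimension in characteristic $p$, nor whether $\beta_{4}$ is faithful modulo primes $p\ge7$.

The proof has two steps. The first, valid in every characteristic, shows that a representation of small dimension has small \emph{degree}: a product $(x_{1}-1)\cdots(x_{m+1}-1)$ acts as zero whenever the $x_{a}$ are suitable twists with disjoint supports (Lemma \ref{lem:dim}). The second step uses a product $G$ of $L$ parallel twists. When $G-1$ is expanded, the terms involving exactly $j$ of the twists are conjugate to each other, and their number $\binom{L}{j}$ is zero in $K$ for small $j$. We arrange $2m+1$ such products in a chain. The conjugating braids belonging to different links of the chain have disjoint supports, so the bound on the degree applies a second time and forces the two ends of the chain to commute (Theorem \ref{thm:vanish}).

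Our notion of degree is a version, for a single $n$, of the degree of a polynomial coefficient system; see Randal-Williams--Wahl \cite{RW} and Souli\'e \cite{Sou}. The fact that braids can shift one increasing sequence of commuting elements to another underlies the theorem of Gohm--K\"ostler \cite{GK} that braidable sequences are spreadable. Looking for kernel elements among commutators of twists goes back to \cite{LP,Big99}.

Section 2 introduces the degree and recalls the band generators. Section 3 constructs the kernel elements. Theorems \ref{thm:main} and \ref{thm:LKB} are proved in Sections 4 and 5, respectively.

\section{Preliminary Results}

We view $B_{n}$ as the mapping class group of a large disk $D\subset\mathbb{C}$ with marked points $1,\dots,n$. An \emph{arc} is an embedded segment in the interior of $D$ which joins two distinct marked points and contains no other marked point. Write $\tau_{\gamma}$ for the half twist along an arc $\gamma$, so that $\sigma_{i}$ is the half twist along $[i,i+1]$. Disjoint arcs are understood to have distinct endpoints.

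We use three standard facts \cite{FM}. Half twists along disjoint arcs commute. We have $b\tau_{\gamma}b^{-1}=\tau_{b(\gamma)}$ for $b\in B_{n}$. Finally, by the change of coordinates principle, $B_{n}$ is transitive on isotopy classes of ordered $c$-tuples of pairwise disjoint arcs, for every $c$.

Throughout, $R$ is a commutative ring.

\begin{definition}
A \emph{$1$-twist} is a half twist. A \emph{$2$-twist} is a braid $\tau_{\gamma}\tau_{\delta}^{-1}$, where $\gamma$ and $\delta$ are disjoint arcs. For $r\in\{1,2\}$, a family of $r$-twists $x_{1},\dots,x_{c}$ is \emph{disjoint} if it can be written using $rc$ pairwise disjoint arcs.

For an $R[B_{n}]$-module $U$, we write $\deg_{r}U\le k$ if
\begin{equation}\label{eq:deg}
(x_{1}-1)(x_{2}-1)\cdots(x_{k+1}-1)\,U=0
\end{equation}
for every disjoint family of $r$-twists $x_{1},\dots,x_{k+1}$.
\end{definition}

The case $r=2$ will serve for Theorem \ref{thm:main}, and the case $r=1$ for Theorem \ref{thm:LKB}.

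\begin{lemma}\label{lem:deg}
Let $U$ and $V$ be $R[B_{n}]$-modules, and let $r\in\{1,2\}$.
\begin{description}
\item[(a)] If \eqref{eq:deg} holds for one disjoint family of $k+1$ $r$-twists, then $\deg_{r}U\le k$.
\item[(b)] If $\deg_{1}U\le k$, then $\deg_{2}U\le k$.
\item[(c)] If $\deg_{r}V\le m$, then $\deg_{r}\End_{R}(V)\le2m$, where $B_{n}$ acts on $\End_{R}(V)$ by conjugation.
\end{description}
\end{lemma}

\begin{proof}
Any two disjoint families of $k+1$ $r$-twists are simultaneously conjugate, which gives (a). For (b), substitute
\[
\tau_{\gamma}\tau_{\delta}^{-1}-1=\tau_{\delta}^{-1}\bigl((\tau_{\gamma}-1)-(\tau_{\delta}-1)\bigr)
\]
into each factor of \eqref{eq:deg} and expand. All the half twists involved commute.

For (c), the element $x-1$ sends $F\in\End_{R}(V)$ to $\bigl((x-1)F-F(x-1)\bigr)x^{-1}$. Hence, for a disjoint family $x_{1},\dots,x_{2m+1}$, the product of the elements $x_{a}-1$ sends $F$ to
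\[
\sum_{S\subset\{1,\dots,2m+1\}}\pm\Bigl(\prod_{a\in S}(x_{a}-1)\Bigr)F\Bigl(\prod_{a\notin S}(x_{a}-1)\Bigr)(x_{1}\cdots x_{2m+1})^{-1}.
\]
Either $S$ or its complement has at least $m+1$ elements, so every summand is zero.
\end{proof}

For $1\le u<v\le n$, the \emph{band generator} of Birman--Ko--Lee \cite{BKL} is
\[
a_{u,v}:=(\sigma_{v-1}\cdots\sigma_{u+1})\,\sigma_{u}\,(\sigma_{v-1}\cdots\sigma_{u+1})^{-1}.
\]
It is the half twist along the semicircle with endpoints $u$ and $v$, all semicircles being drawn on the same side of the real axis. In particular $a_{u,u+1}=\sigma_{u}$. Two semicircles with four distinct endpoints are disjoint unless their endpoints alternate along the real axis.

\begin{lemma}\label{lem:band}
If $v\ge u+3$, then $s:=\sigma_{u}\sigma_{v-1}^{-1}$ satisfies $s\,a_{u,v}\,s^{-1}=a_{u+1,v-1}$.
\end{lemma}

\begin{proof}
By definition, $\sigma_{v-1}^{-1}a_{u,v}\sigma_{v-1}=a_{u,v-1}$. The generator $\sigma_{u}$ commutes with $\sigma_{v-2}\cdots\sigma_{u+2}$, and by the braid relation it conjugates $\sigma_{u+1}\sigma_{u}\sigma_{u+1}^{-1}$ to $\sigma_{u+1}$. Thus $\sigma_{u}a_{u,v-1}\sigma_{u}^{-1}=a_{u+1,v-1}$.
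\end{proof}

We will use the Burau representation in characteristic zero to check that our braids are nontrivial. Let $\varepsilon_{1},\dots,\varepsilon_{n}$ be the standard column vectors of $\mathbb{Q}(t)^{n}$, and put
\[
y_{u,v}:=-t\,\varepsilon_{u}+(1-t)\sum_{u<j<v}\varepsilon_{j}+\varepsilon_{v},\qquad
\varphi_{u,v}:=\varepsilon_{u}^{T}-\varepsilon_{v}^{T}.
\]

\begin{lemma}\label{lem:burau}
We have
\[
\beta_{n}(a_{u,v})=I+y_{u,v}\varphi_{u,v},\qquad\beta_{n}(a_{u,v})^{-1}=I+t^{-1}y_{u,v}\varphi_{u,v}.
\]
Moreover, $\varphi_{u,v}\,y_{u',v'}=0$ if the two semicircles are disjoint, and $\varphi_{u,v}\,y_{u',v'}=t-1$ if $u<u'<v<v'$.
\end{lemma}

\begin{proof}
For $v=u+1$, the first formula is the definition of $\beta_{n}$. The general case follows by induction from $a_{u,v+1}=\sigma_{v}a_{u,v}\sigma_{v}^{-1}$, because $\beta_{n}(\sigma_{v})\,y_{u,v}=y_{u,v+1}$ and $\varphi_{u,v+1}\,\beta_{n}(\sigma_{v})=\varphi_{u,v}$. The second formula follows from $\varphi_{u,v}\,y_{u,v}=-1-t$.

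If the semicircles are disjoint, the coordinates of $y_{u',v'}$ at $u$ and $v$ are both $0$ or both $1-t$. If $u<u'<v<v'$, they are $0$ and $1-t$, respectively.
\end{proof}

\section{The Braids $\omega_{r,L,M}$}

In this section, fix $r\in\{1,2\}$ and integers $L,M\ge2$, and suppose that $n\ge2rLM+2$. Divide $\{1,\dots,2rLM+2\}$ into intervals of consecutive integers, named from left to right
\[
I_{1},\quad I_{2},\,J_{1},\quad I_{3},\,J_{2},\quad\dots,\quad I_{M+1},\,J_{M},\quad J_{M+1},
\]
where $|I_{i}|=|J_{i}|=rL$ for $1\le i\le M$ and $|I_{M+1}|=|J_{M+1}|=1$. Thus
\begin{equation}\label{eq:order}
I_{i}<I_{i+1}<J_{i}<J_{i+1}\quad(1\le i\le M),\qquad J_{i}<I_{i+2}\quad(1\le i\le M-1).
\end{equation}
Let $u(i,j)$ be the $j$-th smallest element of $I_{i}$, and let $v(i,j)$ be the $j$-th largest element of $J_{i}$. Put
\[
e_{i,j}:=a_{u(i,j),\,v(i,j)},\qquad e:=e_{M+1,1}.
\]
For fixed $i$, the semicircles of the $e_{i,j}$ are nested and form a band from $I_{i}$ to $J_{i}$. By \eqref{eq:order}, two of these bands cross exactly when their indices are consecutive.

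\begin{definition}
For $1\le i\le M$ and $1\le l\le L$, define an $r$-twist
\[
g_{i,l}:=\begin{cases}e_{i,l},&r=1,\\ e_{i,2l-1}\,e_{i,2l}^{-1},&r=2,\end{cases}
\]
and put $G_{i}:=g_{i,1}g_{i,2}\cdots g_{i,L}$. Define
\[
\widetilde{e}:=(G_{2}\cdots G_{M})\,e\,(G_{2}\cdots G_{M})^{-1},\qquad
\omega_{r,L,M}:=G_{1}\,\widetilde{e}\,G_{1}^{-1}\,\widetilde{e}^{\,-1}.
\]
\end{definition}

\begin{definition}
For $1\le i\le M$, the \emph{shift group} $H_{i}$ is the subgroup of $B_{n}$ generated by the $2$-twists
\[
s_{i,j}:=\sigma_{u(i,j)}\,\sigma_{v(i,j)-1}^{-1},\qquad1\le j<rL.
\]
\end{definition}

The shift group moves only the two ends of the $i$-th band. It therefore commutes even with the bands that cross the $i$-th one, as recorded in (c) below.

\begin{lemma}\label{lem:comm}
The following hold.
\begin{description}
\item[(a)] For each $i\le M$, the family of $r$-twists $g_{i,1},\dots,g_{i,L}$ is disjoint.
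\item[(b)] $G_{i}$ commutes with $G_{i'}$ if $|i-i'|\ge2$, and with $e$ if $i<M$.
\item[(c)] $s_{i,j}$ commutes with $e_{i',j'}$ unless $i'=i$ and $j'\in\{j,j+1\}$. Also, $s_{i,j}e_{i,j}s_{i,j}^{-1}=e_{i,j+1}$.
\item[(d)] Every family of the form $s_{1,j_{1}},\dots,s_{M,j_{M}}$ is disjoint. In particular, $H_{i}$ and $H_{i'}$ commute elementwise for $i\ne i'$.
\end{description}
\end{lemma}

\begin{proof}
Part (a) holds because the semicircles in one band are nested, and (b) follows from \eqref{eq:order}. The two arcs of $s_{i,j}$ join the adjacent points $u(i,j),u(i,j+1)\in I_{i}$ and the adjacent points $v(i,j+1),v(i,j)\in J_{i}$. A semicircle joining adjacent points is disjoint from every semicircle with which it shares no endpoint. This proves (d) and the first statement of (c). The second statement of (c) is Lemma \ref{lem:band}.
\end{proof}

For $T\subset\{1,\dots,L\}$, define an element of the integral group ring by
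\[
X_{i,T}:=\prod_{l\in T}(g_{i,l}-1).
\]
We abbreviate $\{1,\dots,c\}$ to $[c]$.

\begin{lemma}\label{lem:shift}
For each $i\le M$ and each $T\subset[L]$ with $|T|=c$, there exists $h_{i,T}\in H_{i}$ such that
\[
X_{i,T}=h_{i,T}\,X_{i,[c]}\,h_{i,T}^{-1}.
\]
\end{lemma}

\begin{proof}
We claim that for any $1\le j_{1}<\dots<j_{b}\le rL$, there is $h\in H_{i}$ such that $he_{i,a}h^{-1}=e_{i,j_{a}}$ for all $1\le a\le b$. We use induction on $j_{1}+\dots+j_{b}$. If $j_{a}=a$ for all $a$, take $h=1$. Otherwise, putting $j_{0}:=0$, there is an index $a$ with $j_{a}-1>j_{a-1}$. Let $h'$ be given by the induction hypothesis for the sequence in which $j_{a}$ is replaced by $j_{a}-1$. By Lemma \ref{lem:comm} (c), the element $h:=s_{i,j_{a}-1}h'$ has the required property.

For $r=1$, apply the claim to the elements of $T$. For $r=2$, apply it to the $2c$ numbers $2l-1,\,2l$ with $l\in T$. In both cases, $h$ conjugates $g_{i,1},\dots,g_{i,c}$ to the twists $g_{i,l}$, $l\in T$.
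\end{proof}

\begin{lemma}\label{lem:chain}
Let $U$ be an $R[B_{n}]$-module, and suppose that $\xi\in U$ is fixed by $G_{1},\dots,G_{M-1}$. Then
\[
(G_{1}-1)\,G_{2}\cdots G_{M}\,\xi=(G_{1}-1)(G_{2}-1)\cdots(G_{M}-1)\,\xi.
\]
\end{lemma}

\begin{proof}
Put $\xi_{M+1}:=\xi$ and $\xi_{i}:=G_{i}\xi_{i+1}$. For $1\le i\le M-1$, the braid $G_{i}$ fixes $\xi_{i+2}$ by the hypothesis and Lemma \ref{lem:comm} (b). Therefore
\[
(G_{i}-1)\,\xi_{i+1}=(G_{i}-1)(\xi_{i+1}-\xi_{i+2})=(G_{i}-1)(G_{i+1}-1)\,\xi_{i+2}.
\]
Apply this for $i=1,\dots,M-1$ in turn.
\end{proof}

\begin{theorem}\label{thm:nontrivial}
The braid $\omega_{r,L,M}$ is nontrivial.
\end{theorem}

\begin{proof}
Let $B_{n}$ act on $\mathbb{Q}(t)^{n}$ through $\beta_{n}$. Denote by $\mathbf{y}_{i,j}$ and $\boldsymbol{\varphi}_{i,j}$ the column and the row attached to $e_{i,j}$ in Lemma \ref{lem:burau}. Put $c_{j}:=t^{-1}$ if $r=2$ and $j$ is even, and $c_{j}:=1$ otherwise. The semicircles in one band are disjoint, so Lemma \ref{lem:burau} gives
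\[
\beta_{n}(G_{i})=I+\sum_{j=1}^{rL}c_{j}\,\mathbf{y}_{i,j}\boldsymbol{\varphi}_{i,j}.
\]
Put $\xi:=\mathbf{y}_{M+1,1}$, $z_{i}:=\sum_{j}c_{j}\mathbf{y}_{i,j}$ for $i\le M$, and $C:=\sum_{j}c_{j}$. The scalar $C$ equals $L$ or $L(1+t^{-1})$, and is nonzero in $\mathbb{Q}(t)$. By \eqref{eq:order} and Lemma \ref{lem:burau}, the vector $\xi$ is fixed by $G_{1},\dots,G_{M-1}$, and
\[
(G_{M}-1)\,\xi=(t-1)\,z_{M},\qquad(G_{i}-1)\,z_{i+1}=(t-1)\,C\,z_{i}\quad(1\le i<M).
\]
For $w:=G_{2}\cdots G_{M}\,\xi$, Lemma \ref{lem:chain} now yields
\begin{equation}\label{eq:w}
(G_{1}-1)\,w=(t-1)^{M}C^{M-1}z_{1}.
\end{equation}

The image of $\beta_{n}(\widetilde{e})-I$ is the line spanned by $w$. If $G_{1}$ commuted with $\widetilde{e}$, it would preserve this line, and $z_{1}$ would be a multiple of $w$ by \eqref{eq:w}. But $w$ is a linear combination of the $\mathbf{y}_{i,j}$ with $i\ge2$, so its first coordinate is $0$, whereas the first coordinate of $z_{1}$ is $-t$.
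\end{proof}

The next theorem is the only step that depends on the characteristic.

\begin{theorem}\label{thm:vanish}
Let $m\ge1$ and $M=2m+1$. Suppose that
\begin{equation}\label{eq:binom}
\binom{L}{c}=0\ \text{ in }R\qquad\text{for }1\le c\le2m.
\end{equation}
Then $\omega_{r,L,M}$ acts trivially on every $R[B_{n}]$-module $V$ with $\deg_{r}V\le m$.
\end{theorem}

\begin{proof}
Let $\rho$ denote the action on $V$. Put $U:=\End_{R}(V)$, with the action by conjugation, and $\xi:=\rho(e)\in U$. By Lemma \ref{lem:deg}, we have
\begin{equation}\label{eq:degU}
\deg_{r}U\le2m,\qquad\deg_{2}U\le2m.
\end{equation}
By Lemma \ref{lem:comm}, $\xi$ is fixed by $G_{1},\dots,G_{M-1}$ and by $H_{1},\dots,H_{M}$. We must prove that $G_{1}$ fixes $\rho(\widetilde{e})=G_{2}\cdots G_{M}\,\xi$. By Lemma \ref{lem:chain}, this means that
\[
\eta:=(G_{1}-1)(G_{2}-1)\cdots(G_{M}-1)\,\xi
\]
is zero.

Expanding $G_{i}=\prod_{l}\bigl(1+(g_{i,l}-1)\bigr)$ gives $G_{i}-1=\sum_{T\ne\emptyset}X_{i,T}$. By \eqref{eq:degU} and Lemma \ref{lem:comm} (a), the element $X_{i,T}$ annihilates $U$ when $|T|>2m$. Hence
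\[
\eta=\sum_{T_{1},\dots,T_{M}}X_{1,T_{1}}\cdots X_{M,T_{M}}\,\xi,
\]
where each $T_{i}$ runs over the subsets of $[L]$ with $1\le|T_{i}|\le2m$.

Put $c_{i}:=|T_{i}|$, and write $X_{i,T_{i}}=h_{i,T_{i}}X_{i,[c_{i}]}h_{i,T_{i}}^{-1}$ by Lemma \ref{lem:shift}. For $i'\ne i$, every element of $H_{i}$ commutes with $H_{i'}$ and with $X_{i',[c_{i'}]}$, by Lemma \ref{lem:comm} (c) and (d). We may therefore move each $h_{i,T_{i}}$ to the far left, and each $h_{i,T_{i}}^{-1}$ to the far right, where it fixes $\xi$. This gives
\[
X_{1,T_{1}}\cdots X_{M,T_{M}}\,\xi=h_{1,T_{1}}\cdots h_{M,T_{M}}\,X_{1,[c_{1}]}\cdots X_{M,[c_{M}]}\,\xi.
\]
Collecting the terms with the same $c_{1},\dots,c_{M}$, we obtain
\begin{equation}\label{eq:eta}
\eta=\sum_{1\le c_{1},\dots,c_{M}\le2m}\theta_{1,c_{1}}\cdots\theta_{M,c_{M}}\,X_{1,[c_{1}]}\cdots X_{M,[c_{M}]}\,\xi,
\qquad\theta_{i,c}:=\sum_{|T|=c}h_{i,T}.
\end{equation}

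The element $\theta_{i,c}\in R[H_{i}]$ has augmentation $\binom{L}{c}$, which is zero by \eqref{eq:binom}. The augmentation ideal of $R[H_{i}]$ is generated, as a left ideal, by the elements $s_{i,j}-1$. Since the shift groups commute with each other, $\theta_{1,c_{1}}\cdots\theta_{M,c_{M}}$ is a sum of left multiples of products
\[
(s_{1,j_{1}}-1)\cdots(s_{M,j_{M}}-1).
\]
Each of these products comes from a disjoint family of $M=2m+1$ $2$-twists, by Lemma \ref{lem:comm} (d), so it annihilates $U$ by \eqref{eq:degU}. Thus every summand in \eqref{eq:eta} is zero.
\end{proof}

\begin{remark}\label{rem:binom}
If $pR=0$ and $L$ is a power of $p$ greater than $2m$, then \eqref{eq:binom} holds because $(1+x)^{L}=1+x^{L}$ in $R[x]$. If $NR=0$ for an integer $N\ge2$, then \eqref{eq:binom} holds for $L=N\,(2m)!$, because $\binom{L}{c}=\frac{L}{c}\binom{L-1}{c-1}$.
\end{remark}

\section{Proof of Theorem 1.1}

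It remains to bound the degree of a representation in terms of its dimension. We use the theorem of Gorin--Lin \cite{GL} that the commutator subgroup of $B_{5}$ is perfect.

\begin{lemma}\label{lem:dim}
Let $K$ be any field, and let $V$ be a $K[B_{n}]$-module such that
\[
\dim_{K}V<\binom{\lfloor n/5\rfloor}{m+1}.
\]
Then $\deg_{2}V\le m$.
\end{lemma}

\begin{proof}
After extending scalars, we may assume that $K$ is algebraically closed. Put $\nu:=\lfloor n/5\rfloor$; the hypothesis implies $\nu\ge m+1$. For $1\le a\le\nu$, let $\Gamma_{a}$ be the commutator subgroup of $\langle\sigma_{5a-4},\dots,\sigma_{5a-1}\rangle\cong B_{5}$. These groups generate a subgroup $\Gamma=\Gamma_{1}\times\dots\times\Gamma_{\nu}$ of $B_{n}$.

Let $\mathfrak{a}_{a}$ be the augmentation ideal of $K[\Gamma_{a}]$. Since $\mathfrak{a}_{a}/\mathfrak{a}_{a}^{2}\cong\Gamma_{a}^{\mathrm{ab}}\otimes K=0$, we have $\mathfrak{a}_{a}^{2}=\mathfrak{a}_{a}$. The factors $\Gamma_{a}$ commute, so
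\[
\mathfrak{a}:=\mathfrak{a}_{1}\cdots\mathfrak{a}_{m+1}K[\Gamma]
\]
is a two-sided ideal of $K[\Gamma]$ with $\mathfrak{a}^{2}=\mathfrak{a}$. It contains
\[
\prod_{a=1}^{m+1}\left(\sigma_{5a-4}\,\sigma_{5a-2}^{-1}-1\right).
\]
By Lemma \ref{lem:deg} (a), it suffices to show that $\mathfrak{a}V=0$.

Suppose that $\mathfrak{a}V\ne0$. If $\mathfrak{a}$ annihilated all composition factors of $V$ as a $K[\Gamma]$-module, then $\mathfrak{a}=\mathfrak{a}^{\dim V}$ would annihilate $V$. Hence there is a composition factor $W$ with $\mathfrak{a}W\ne0$. Define the \emph{support} of a composition factor to be the set of indices $a$ such that $\Gamma_{a}$ acts nontrivially on it. The support of $W$ contains $1,\dots,m+1$. Denote its size by $s\ge m+1$.

As $K$ is algebraically closed, $W$ is an outer tensor product $W_{1}\otimes\dots\otimes W_{\nu}$ of simple $K[\Gamma_{a}]$-modules. A perfect group has no nontrivial one-dimensional representation, so $\dim W\ge2^{s}$.

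For any permutation $\pi$ of $\{1,\dots,\nu\}$, there is a braid $b$ such that $b\Gamma_{a}b^{-1}=\Gamma_{\pi(a)}$ for all $a$. Indeed, take a suitable braid on $\nu$ strands and replace each strand by five parallel ones. Applying $b$ to a composition series of the $K[\Gamma]$-module $V$ gives another composition series. The new factors have the same dimensions as the old ones, and their supports are moved by $\pi$. By the Jordan--H\"older theorem, every $s$-element subset of $\{1,\dots,\nu\}$ is the support of a composition factor of dimension at least $2^{s}$. Factors with different supports are not isomorphic, and therefore
\[
\dim V\ge2^{s}\binom{\nu}{s}\ge\binom{s}{m+1}\binom{\nu}{s}=\binom{\nu}{m+1}\binom{\nu-m-1}{s-m-1}\ge\binom{\nu}{m+1}.
\]
This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $n\ge4L(2m+1)+2$, the braid $\omega:=\omega_{2,L,2m+1}$ is defined in $B_{n}$, and it is nontrivial by Theorem \ref{thm:nontrivial}. Let $V$ be a representation of dimension $d<\binom{\lfloor n/5\rfloor}{m+1}$ over a field of characteristic $p$. Then $\deg_{2}V\le m$ by Lemma \ref{lem:dim}. By Theorem \ref{thm:vanish} and Remark \ref{rem:binom}, $\omega$ acts trivially on $V$. This proves the first statement.

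Now suppose that $n\ge64p$. Put $x:=\frac14\sqrt{n/p}$ and $k:=\lfloor x\rfloor\ge2$, and take $m:=k-1$. The minimality of $L$ gives $L\le2mp$, so
\[
4L(2m+1)+2\le8p(k-1)(2k-1)+2\le16pk^{2}\le n.
\]
By the first statement, the dimension $d$ of a faithful representation in characteristic $p$ satisfies
\[
d\ge\binom{\lfloor n/5\rfloor}{k}\ge\left(\frac{\lfloor n/5\rfloor}{k}\right)^{k}.
\]
Since $p\ge2$ and $n\ge128$, we have $k\le\sqrt{n}/(4\sqrt{2})$ and $\lfloor n/5\rfloor\ge(n-4)/5\ge n/(4\sqrt{2})$. Thus $d\ge n^{k/2}$. Finally, $x<k+1\le3k/2$, so $k/2\ge x/3=\sqrt{n/p}/12$.
\end{proof}

The same bound holds over rings such as $(\mathbb{Z}/p^{a})\left[q^{\pm1},t^{\pm1}\right]$.

\begin{corollary}
Let $R$ be a commutative ring in which the prime $p$ is nilpotent, and let $n\ge64p$. If $B_{n}$ embeds in $\GL(d,R)$, then $d\ge n^{\sqrt{n/p}/12}$.
\end{corollary}

\begin{proof}
Let $\rho:B_{n}\to\GL(d,R)$ be a homomorphism with $d<n^{\sqrt{n/p}/12}$, and let $\omega$ be the braid used above for $m=k-1$. The residue field of every prime ideal of $R$ has characteristic $p$. Hence the entries of $Y:=\rho(\omega)-I$ lie in every prime ideal. They are nilpotent, and so is $Y$. Since $p$ is also nilpotent, $(I+Y)^{p^{b}}=I$ for large $b$. As $B_{n}$ is torsion-free, $\omega^{p^{b}}$ is a nontrivial element of $\ker\rho$.
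\end{proof}

\section{Proof of Theorem 1.2}

For the Lawrence representations, the degree can be read off from a basis. We begin with Krammer's matrices \cite{Kra}. Let $\mathcal{K}_{n}$ be his representation, a free $\Lambda$-module with basis $x_{i,j}$, $1\le i<j\le n$. We need only the action of $\sigma_{k}$ on those $x_{i,j}$ for which $\{i,j\}$ and $\{k,k+1\}$ are disjoint:
\begin{equation}\label{eq:krammer}
\sigma_{k}x_{i,j}=\begin{cases}x_{i,j},&j<k\ \text{ or }\ k+1<i,\\ x_{i,j}+tq^{k-i}(q-1)^{2}x_{k,k+1},&i<k<k+1<j.\end{cases}
\end{equation}

\begin{lemma}\label{lem:krammer}
For $n\ge6$, we have $\deg_{1}\mathcal{K}_{n}\le2$.
\end{lemma}

\begin{proof}
Given $x_{i,j}$, choose $k\in\{1,3,5\}$ such that $\{k,k+1\}$ is disjoint from $\{i,j\}$. By \eqref{eq:krammer}, $(\sigma_{k}-1)x_{i,j}$ is a multiple of $x_{k,k+1}$, and $x_{k,k+1}$ is fixed by $\sigma_{k'}$ for $k'\in\{1,3,5\}\setminus\{k\}$. Thus $(\sigma_{1}-1)(\sigma_{3}-1)(\sigma_{5}-1)$ annihilates every basis vector, and Lemma \ref{lem:deg} (a) applies.
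\end{proof}

For general $m$, we use the description in \cite[Sections 2--3]{Big04}. Let $\mathcal{C}$ be the space of unordered configurations of $m$ points in $D\setminus\{1,\dots,n\}$, with a base configuration on $\partial D$. It carries a $B_{n}$-invariant local system of free $\Lambda$-modules of rank one. The module $\mathcal{L}_{n,m}$ is the $m$-th Borel--Moore homology of $\mathcal{C}$ with coefficients in this local system. A homeomorphism acts through its lift to the local system which is the identity over the base configuration.

The module $\mathcal{L}_{n,m}$ is free, with one basis vector for each tuple $\mu=(\mu_{1},\dots,\mu_{n-1})$ of nonnegative integers with sum $m$. This vector is represented by the cell of configurations having $\mu_{i}$ points on the open segment $(i,i+1)$ for each $i$.

\begin{lemma}\label{lem:lawrence}
For $n\ge3m+2$, we have $\deg_{1}\mathcal{L}_{n,m}\le m$.
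\end{lemma}

\begin{proof}
Put $\mu_{0}=\mu_{n}=0$. Represent $\sigma_{k}$ by a homeomorphism supported in a thin disk $D_{k}$ around $[k,k+1]$. The configurations avoiding $D_{k}$ form a connected subspace of $\mathcal{C}$, which contains the base configuration and is fixed pointwise. The lift of $\sigma_{k}$ is therefore the identity over this subspace. It follows that $\sigma_{k}$ fixes the basis vector indexed by $\mu$ whenever $\mu_{k-1}=\mu_{k}=\mu_{k+1}=0$.

The $m+1$ sets $\{k-1,k,k+1\}$ for $k=1,4,\dots,3m+1$ are pairwise disjoint, and $\mu$ has at most $m$ nonzero entries. Hence every basis vector is fixed by one of the commuting generators $\sigma_{1},\sigma_{4},\dots,\sigma_{3m+1}$. Thus $(\sigma_{1}-1)(\sigma_{4}-1)\cdots(\sigma_{3m+1}-1)$ acts as zero, and Lemma \ref{lem:deg} (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LKB}]
A bound on the degree passes to quotient modules. Suppose that $n\ge2L(2m+1)+2$. The braid $\omega_{1,L,2m+1}\in B_{n}$ is nontrivial by Theorem \ref{thm:nontrivial}. By Lemma \ref{lem:lawrence}, Theorem \ref{thm:vanish} and Remark \ref{rem:binom}, it acts trivially on $\mathcal{L}_{n,m}/p\mathcal{L}_{n,m}$. The same argument with $L=N\,(2m)!$ applies to $\mathcal{L}_{n,m}/N\mathcal{L}_{n,m}$.

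For $m=2$, Lemma \ref{lem:krammer} shows in the same way that $\omega_{1,L,5}$ acts trivially on $\mathcal{K}_{n}/p\mathcal{K}_{n}$ when $n\ge10L+2$. The smallest power $L$ of $p$ greater than $4$ is $8$ for $p=2$, $9$ for $p=3$, and $p$ for $p\ge5$.
\end{proof}

\begin{remark}
Several integral forms of the Lawrence representations are in use. Since \eqref{eq:deg} holds over $\mathbb{Q}(q,t)$, it holds on every $B_{n}$-invariant $\Lambda$-submodule of $\mathcal{L}_{n,m}\otimes\mathbb{Q}(q,t)$. Theorem \ref{thm:LKB} is therefore true for all of these forms, with the same kernel elements.
\end{remark}

\begin{example}
Take $p=5$ and $n=52$. Write $P_{u,v}:=\prod_{j=0}^{4}a_{u+j,\,v-j}$, and put
\[
b:=P_{6,25}\,P_{16,35}\,P_{26,45}\,P_{36,51}.
\]
The braids $P_{1,15}$ and $b\,a_{46,52}\,b^{-1}$ do not commute in $B_{52}$, but their Lawrence--Krammer--Bigelow matrices commute over $\mathbb{F}_{5}\left[q^{\pm1},t^{\pm1}\right]$.
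\end{example}

The shift groups permute the strands, and our argument gives no bound for the pure braid group. A faithful representation of the pure braid group of dimension $d$ induces one of $B_{n}$ of dimension $n!\,d$, which Theorem \ref{thm:main} does not exclude. We close with the problem that remains.

\begin{question}
Let $p$ be a prime and $n\ge4$. Does $B_{n}$ have a faithful finite-dimensional representation in characteristic $p$? If so, must its dimension grow at least exponentially in $n$?
\end{question}

\end{document}
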